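\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{MT}{Main Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SN}{SN}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\fr}{{\circ}}
\newcommand{\dn}{{\bullet}}
\newcommand{\hr}{{\triangleright}}
\newcommand{\hl}{{\triangleleft}}

\begin{document}

\title{Long-Range Entanglement in Gibbs States of Quantum Lattice Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At any positive temperature, the Gibbs state of a quantum spin chain is separable between distant regions, and its Schmidt number across a cut is bounded independently of the length of the chain. We show that both facts are special to one dimension. We first prove that, for every bounded finite-range interaction in dimension $d\geq 2$, the logarithm of the Schmidt number across the middle of a cube of side $2L$ is at most $L^{d-1/2+o(1)}$. We then use lattice trees to construct a translation-invariant interaction that attains this exponent, and so violates the area law. Its Gibbs state has exponentially decaying correlations, yet is entangled between regions at every distance.
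\end{abstract}

\maketitle

\section{Introduction}

A quantum spin system on a finite set $\Lambda\subset\mathbb{Z}^{d}$, in equilibrium at inverse temperature $\beta$, is described by the Gibbs state
\begin{equation}
\rho_{\Lambda}=Z_{\Lambda}^{-1}e^{-\beta H_{\Lambda}},\qquad Z_{\Lambda}=\Tr e^{-\beta H_{\Lambda}} .
\end{equation}
Keep two regions and discard the rest of the system. Is there a distance, independent of the regions, beyond which their joint state must be separable? If we instead cut $\Lambda$ in two, how large a Schmidt rank is needed to write $\rho_{\Lambda}$ exactly as a mixture of pure states?

Approximate answers are known in every dimension. Wolf, Verstraete, Hastings and Cirac \cite{WVHC} bounded the mutual information across a cut by a multiple of its area. Kuwahara and Saito \cite{KS} showed that suitable measures of the entanglement between two regions decay exponentially with their distance at any temperature. These results say that entanglement is small, and leave open whether it is absent.

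Exact answers are more recent. Bakshi, Liu, Moitra and Tang \cite{BLMT} proved that above a constant temperature the Gibbs state is a mixture of product states. For chains, both questions have now been answered at all temperatures. Scalet \cite{Scalet} proved that there is a finite \textit{entanglement length}: once an interval of that length is removed, the two remaining half-chains are separable. This is called spatial sudden death of entanglement. Bakshi, Choi and Pilatowsky-Cameo \cite{BCP} proved that the Gibbs state of a chain is exactly a mixture of matrix product states of bounded bond dimension. The natural extensions to $d\geq2$ would be a finite entanglement length and a Schmidt number $\exp(O(L^{d-1}))$ across a cube of side $2L$. Both hold for commuting interactions. To our knowledge, neither has been proved or disproved in general.

Much of what is special about chains goes back to Araki's locality estimate for complex time \cite{Araki}. Bouch \cite{Bouch} showed that this estimate fails in the plane. He found lattice trees with $n$ edges that can be grown in $n!/C^{n}$ orders, enough to cancel the factorial in the exponential series, together with an interaction for which these orders all contribute with the same sign. The idea has since been used to study operator growth \cite{Cao1}. Pettinari \cite{Pettinari} and Wesle \cite{Wesle} have recently found other surprises in equilibrium states, concerning the weak Gibbs property and relative entropy.

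Here we use Bouch's idea to answer both questions about entanglement. Let $\Lambda_{L}=\{1-L,\dots,L\}^{d}$, and let $\SN_{L}$ be the Schmidt number of $\rho_{\Lambda_{L}}$ between the halves $x_{1}\leq0$ and $x_{1}\geq1$.

\begin{MT}
Let $d\geq2$ and $0<\varepsilon\leq1$. There is a translation-invariant interaction $\Phi$ of range two on $\mathbb{Z}^{d}$, with $26$ states per site and $\|\Phi(X)\|\leq6\varepsilon$ whenever $|X|>1$, such that the following hold for every $\beta\geq1$.
\begin{enumerate}
\item The states $\rho_{\Lambda}$ have exponentially decaying correlations, uniformly in $\Lambda$, and converge to a state $\omega$ as $\Lambda\uparrow\mathbb{Z}^{d}$.
\item For every $r\geq2$ there are a set $A\subset\{x_{1}\leq0\}$ of $O(r^{2}\log r)$ sites and a set $B\subset\{x_{1}\geq r\}$ of two sites that are entangled in $\omega$, and in $\rho_{\Lambda}$ for all large $\Lambda$.
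\item There is a constant $c>0$ such that $\log\SN_{L}\geq cL^{d-1/2}/\sqrt{\log L}$ for all large $L$.
\end{enumerate}
\end{MT}

The entanglement in (2) is distillable: after a successful projection on each of $A$ and $B$, two qubits are in a Bell state with fidelity at least $1-e^{-r^{2}}$. The exponent in (3) is the largest possible. Indeed, Theorem~\ref{upper} gives $\log\SN_{L}\leq CL^{d-1/2}\sqrt{\log L}$ for every bounded finite-range interaction at every positive temperature.

We use a lattice tree as an amplifier. Each of its $n$ sites stores an energy $U$, which can be released only after a trigger has fired at the root. Because the tree can be grown in so many orders, the release costs only a factor $e^{-O(n\log U)}$ in imaginary time, while it gains $e^{\beta Un}$. So if the tree is observed to be charged, the Gibbs weight is dominated by histories in which the trigger fires. We arrange that it can fire only when certain distant qubits are in Bell states. The delicate point is that the region between $A$ and $B$ is traced out, and its thermal fluctuations must be unable to imitate the trigger.

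The observation on which we condition is exponentially rare, so there is no conflict with the approximate results above. The interaction is artificial, and we claim nothing about familiar models such as the Heisenberg magnet.

\section{Quantum Spin Systems}

Each site of $\mathbb{Z}^{d}$ carries a copy of $\mathbb{C}^{q}$. An interaction $\Phi$ assigns to each finite set $X$ a self-adjoint operator $\Phi(X)$ acting on the sites of $X$, and $H_{\Lambda}=\sum_{X\subset\Lambda}\Phi(X)$. It has range $R$ if $\Phi(X)=0$ whenever two points of $X$ differ by more than $R$ in some coordinate. It is bounded if $\sup_{X}\|\Phi(X)\|<\infty$. We write $\rho_{\Lambda}(F)$ for the expectation of an observable $F$, $\spt F$ for its support, and $\dist$ for the graph distance. Logarithms are natural.

Let $\sigma\neq0$ be a positive operator on a finite-dimensional space $\mathcal{H}_{1}\otimes\mathcal{H}_{2}$. Its \textit{Schmidt number} $\SN(\sigma)$ is the least $k$ such that $\sigma$ is a sum of operators $|v\rangle\langle v|$ in which each $v$ has Schmidt rank at most $k$. We call $\sigma$ \textit{separable} if $\SN(\sigma)=1$, and \textit{entangled} otherwise. For any operator $F$, let $\rk F$ be the least number of products $F_{1}\otimes F_{2}$ with sum $F$. We need three standard facts.

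\begin{enumerate}
\item[(S1)] $\SN(F\sigma F^{*})\leq\rk F\cdot\SN(\sigma)$. Tracing out a tensor factor of $\mathcal{H}_{1}$ or $\mathcal{H}_{2}$ does not increase $\SN$. Both statements follow from the definition.
\item[(S2)] If $\Psi$ projects onto a maximally entangled vector of $\mathbb{C}^{N}\otimes\mathbb{C}^{N}$ and $\sigma$ is a state, then $\Tr(\sigma\Psi)\leq\SN(\sigma)/N$ \cite{TH}.
\item[(S3)] If $\Delta=\Delta^{*}$ and $\Tr\Delta^{2}\leq1$, then $1+\Delta$ is separable \cite{GB}.
\end{enumerate}

The following estimate bounds the Gibbs weight of an invariant subspace. We write $1_{\mathcal{K}}$ for the orthogonal projection onto $\mathcal{K}$.

\begin{lemma}\label{trace}
Suppose $\sum_{X\ni x,\,|X|>1}\|\Phi(X)\|\leq g$ for all $x$. Let $Y\subset\Lambda$, and let $\mathcal{K}$ be an $H_{\Lambda}$-invariant subspace on which the quadratic form of $\sum_{x\in Y}\Phi(\{x\})$ is at least $E$. Then
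\begin{equation}
\Tr\big(1_{\mathcal{K}}\,e^{-\beta H_{\Lambda}}\big)\leq e^{-\beta E}\big(qe^{\beta g}\big)^{|Y|}Z_{\Lambda\setminus Y}.
\end{equation}
\end{lemma}

\begin{proof}
As quadratic forms on $\mathcal{K}$, we have $H_{\Lambda}\geq E-g|Y|+H_{\Lambda\setminus Y}\otimes1_{Y}$. By the min-max principle, the $j$th smallest eigenvalue of $H_{\Lambda}$ on $\mathcal{K}$ is at least the $j$th smallest eigenvalue of the right side on the whole space. Exponentiate and sum over $j$.
\end{proof}

\section{An Upper Bound on the Schmidt Number}

We first show that a volume law is impossible. The rank estimate in the proof is the interpolation argument of Arad, Kitaev, Landau and Vazirani \cite{AKLV}, which was used to approximate Gibbs states in \cite{KAA}. Fact (S3) lets us turn an approximation into an exact decomposition.

\begin{theorem}\label{upper}
Let $d\geq2$, let $\Phi$ be a bounded interaction of finite range, and let $\beta>0$. There is a constant $C$ such that $\log\SN_{L}\leq CL^{d-1/2}\sqrt{\log L}$ for all $L\geq2$.
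\end{theorem}

\begin{proof}
We may assume that $L$ is large. Put $H=H_{\Lambda_{L}}$, $N=|\Lambda_{L}|$ and $y=\beta\|H\|/2=O(N)$. Let $p$ be the Taylor polynomial of $e^{-\beta u/2}$ of degree $D$. If $D+1\geq e^{2}y$ and $|u|\leq\|H\|$, then
\begin{equation}
\big|p(u)e^{\beta u/2}-1\big|\leq e^{2y}\frac{y^{D+1}}{(D+1)!}\leq e^{2y-D-1}.
\end{equation}
We can therefore choose $D=O(N)$ so that the left side is at most $q^{-N}/10$. Then $\Delta=e^{-\beta H}p(H)^{-2}-1$ has norm at most $q^{-N}$, so $\Tr\Delta^{2}\leq1$. Since $e^{-\beta H}=p(H)(1+\Delta)p(H)$, facts (S1) and (S3) give
\begin{equation}\label{SNrank}
\SN_{L}\leq\rk p(H)\leq\sum_{n=0}^{D}\rk H^{n}.
\end{equation}

Let $R\geq1$ be the range and let $k_{0}=\lceil\sqrt{L\log L}\,\rceil$. Consider the planes $x_{1}=iR+\frac12$ for $1\leq i\leq k_{0}$, and write $\rk_{i}$ for the rank across the $i$th plane. Each term of $H$ crosses at most one plane. Thus $H=h_{0}+h_{1}+\dots+h_{k_{0}}$, where $h_{i}$ collects the terms crossing plane $i$ and $h_{0}$ the others. We have $\rk_{i}h_{i}\leq M$ for some $1\leq M=O(L^{d-1})$.

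Fix $n\leq D$ and expand in scalar variables $z_{1},\dots,z_{k_{0}}$:
\begin{equation}
\Big(h_{0}+\sum_{i\geq1}z_{i}h_{i}\Big)^{n}=\sum_{j}z^{j}F_{j}.
\end{equation}
Every multi-index $j$ that occurs has a coordinate $j_{i}\leq n/k_{0}$. Grouping the $F_{j}$ by the first such coordinate, we write $H^{n}=\sum_{j}F_{j}$ as a sum of one element from each of the spaces
\begin{equation}
\mathcal{V}_{i,k}=\operatorname{span}\{F_{j}:j_{i}=k\},\qquad 1\leq i\leq k_{0},\quad 0\leq k\leq n/k_{0}.
\end{equation}
Distinct monomials are linearly independent functions, so $\mathcal{V}_{i,k}$ is spanned by the values at $z_{i}=1$ of
\begin{equation}
\sum_{j:\,j_{i}=k}z^{j}F_{j}=\sum_{n_{0}+\dots+n_{k}=n-k}G^{n_{0}}h_{i}G^{n_{1}}\cdots h_{i}G^{n_{k}},\qquad G=h_{0}+\sum_{i'\neq0,i}z_{i'}h_{i'} .
\end{equation}
No term of $G$ crosses plane $i$, so the binomial theorem gives $\rk_{i}G^{a}\leq a+1$. The right side has at most $(n+1)^{k}$ summands, and hence its rank across plane $i$ is at most $(n+1)^{2k+1}M^{k}$. Since $\dim\mathcal{V}_{i,k}\leq(n+1)^{k_{0}}$, every element of $\mathcal{V}_{i,k}$ has rank at most $(n+1)^{k_{0}+2k+1}M^{k}$ across that plane.

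At most $k_{0}R(2L)^{d-1}$ sites lie between plane $i$ and the middle of the cube. Moving the cut past one site multiplies the rank by at most $q^{2}$. Summing over $i$, $k$ and $n$ in \eqref{SNrank}, we obtain
\begin{equation}
\log\SN_{L}=O\Big(\big(L^{d}/k_{0}+k_{0}\big)\log L+k_{0}L^{d-1}\Big)=O\big(L^{d-1/2}\sqrt{\log L}\big).
\end{equation}
\end{proof}

\section{Lattice Trees}

Let $\mathcal{T}$ be a rooted tree with $n$ vertices. The weight $w(x)$ of a vertex is the number of its descendants, counting $x$ itself. A \textit{growth order} is a listing of the vertices in which each parent precedes its children. The number of growth orders is
\begin{equation}\label{hook}
\frac{n!}{\prod_{x\in\mathcal{T}}w(x)} ;
\end{equation}
see \cite[\S5.1.4]{Knuth} or \cite[Lemma 6.2]{Bouch}. For a path the denominator is $n!$. Bouch \cite[Theorem 6.1]{Bouch} found trees in the plane for which it is only exponential in $n$. We need such trees to fill a square of any given side, and a dyadic construction does this.

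\begin{lemma}\label{tree}
For every $\ell\geq1$ there is a spanning tree of $\{0,\dots,\ell-1\}^{2}$, rooted at the origin, in which the parent of each $x\neq0$ is $x-e_{1}$ or $x-e_{2}$, and $\prod_{x}w(x)\leq e^{8\ell^{2}}$.
\end{lemma}

\begin{proof}
Let $\nu(k)$ be the exponent of $2$ in $k$, with $\nu(0)=\infty$. Take the parent of $x\neq0$ to be $x-e_{1}$ if $\nu(x_{1})\leq\nu(x_{2})$, and $x-e_{2}$ otherwise. The coordinate that decreases is nonzero, so this defines a spanning tree. The quantity $\bar\nu(x)=\max(\nu(x_{1}),\nu(x_{2}))$ never decreases along a path to the root, since a coordinate attaining the maximum is left unchanged at each step.

Suppose $x_{1}x_{2}\neq0$, and let $y$ be a descendant of $x$. Then $0\leq y_{i}-x_{i}<2^{\bar\nu(x)+1}$ for $i=1,2$. Otherwise the $i$th coordinate would be a multiple of $2^{\bar\nu(x)+1}$ somewhere on the path from $y$ to $x$, and $\bar\nu$ would exceed $\bar\nu(x)$ there. Hence $w(x)\leq4^{\bar\nu(x)+1}$. Since
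\begin{equation}
\sum_{k=1}^{\ell-1}(\nu(k)+1)=\sum_{j\geq0}\Big\lfloor\frac{\ell-1}{2^{j}}\Big\rfloor\leq2\ell ,
\end{equation}
these vertices contribute at most $4\ell^{2}\log4<6\ell^{2}$ to $\sum_{x}\log w(x)$. There are at most $2\ell$ vertices on the axes, each of weight at most $\ell^{2}$. They contribute at most $4\ell\log\ell<2\ell^{2}$.
\end{proof}

\section{Counterexample}

We describe the interaction for $d=2$. For $d>2$ we place an independent copy in each plane parallel to the first two axes.

Each site carries a \textit{control symbol} and a \textit{data qubit}, so its Hilbert space is $\mathbb{C}^{13}\otimes\mathbb{C}^{2}$. The thirteen symbols are:
\begin{itemize}
\item the \textit{empty} symbol $\varnothing$;
\item the \textit{line symbols} $\fr$, $\dn$, $\hr$, $\hl$;
\item the \textit{amplifier symbols} $(\alpha,\pm)$, of type $\alpha\in\{\mathsf{e},\mathsf{n},\mathsf{g}_{0},\mathsf{g}_{1}\}$.
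\end{itemize}
We call $\hr$ and $\hl$ \textit{heads}. A site is \textit{occupied} if it is not empty. It is \textit{active} if it carries $\dn$ or a head, and \textit{inactive} otherwise. It is \textit{charged} if it carries some $(\alpha,+)$, and \textit{discharged} if it carries some $(\alpha,-)$.

Let $P$ be the projection onto the Bell vector $(|00\rangle+|11\rangle)/\sqrt2$. We allow the following reversible \textit{moves}. The first four act on two horizontally adjacent sites. Each move comes with an operator $V$ on the data qubits of the sites that it changes, and $V=1$ unless otherwise stated.
\begin{enumerate}
\item[(M1)] $\hr\dn\leftrightarrow\dn\hr$, with $V$ the swap of the two qubits.
\item[(M2)] $\hr\fr\leftrightarrow\dn\hl$, with $V=P$, provided the site just right of the pair is inactive.
\item[(M3)] $\dn\hl\leftrightarrow\hl\dn$.
\item[(M4)] $\fr\hl\leftrightarrow\hr\dn$, provided the site just left of the pair is inactive.
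\item[(M5)] $(\alpha,+)\leftrightarrow(\alpha,-)$ at a site $x$, provided the condition for its type holds:
\begin{itemize}
\item[$\mathsf{e}$:] $x+e_{1}$ is discharged;
\item[$\mathsf{n}$:] $x+e_{2}$ is discharged;
\item[$\mathsf{g}_{0}$:] $x+e_{1}$ carries $\hl$;
\item[$\mathsf{g}_{1}$:] $x+e_{1}$ carries $\hl$ and $x-e_{2}$ is discharged.
\end{itemize}
\end{enumerate}

Given $\varepsilon$, fix $U$ such that
\begin{equation}\label{U}
U\geq683+4\log(2U/\varepsilon).
\end{equation}
For a configuration $s$ of control symbols on $\Lambda$, let $N_{\mathrm{occ}}(s)$ and $N_{+}(s)$ count its occupied and charged sites. For a data vector $\varphi$, put
\begin{equation}\label{H}
H_{\Lambda}\big(|s\rangle\otimes\varphi\big)=\big(30N_{\mathrm{occ}}(s)+UN_{+}(s)\big)|s\rangle\otimes\varphi-\varepsilon\sum_{s\to s'}|s'\rangle\otimes V_{s\to s'}\varphi .
\end{equation}
The sum is over all moves available in $s$, with sites outside $\Lambda$ regarded as empty.

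To see that \eqref{H} comes from an interaction, write the proviso in (M2) or (M4) as $1$ minus the projection onto the active symbols. This splits the move into a two-site term and a three-site term. Then every term $\Phi(X)$ has connected support, preserves the set of occupied sites, and vanishes if any site of $X$ is empty. There are six contributions on a horizontal pair, one on a vertical pair, two on a horizontal triple and one on the L-shaped triple of $\mathsf{g}_{1}$. Each has norm at most $\varepsilon$. So $\|\Phi(X)\|\leq6\varepsilon$ for $|X|>1$, and Lemma~\ref{trace} applies with $g=23$. From now on $\beta\geq1$, so that
\begin{equation}\label{27}
qe^{\beta g}=26e^{23\beta}\leq e^{27\beta}.
\end{equation}

The Gibbs state is a dilute gas of occupied clusters, and a disagreement argument in the manner of \cite{vdB} applies.

\begin{lemma}\label{cluster}
Let $F$ and $G$ be observables in $\Lambda$ with disjoint supports, and let $\Lambda\subset\Lambda'$. Then
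\begin{align}
|\rho_{\Lambda}(FG)-\rho_{\Lambda}(F)\rho_{\Lambda}(G)|&\leq2\|F\|\,\|G\|\,|\spt F|\,2^{-\dist(\spt F,\,\spt G)},\\
|\rho_{\Lambda}(F)-\rho_{\Lambda'}(F)|&\leq2\|F\|\,|\spt F|\,2^{-\dist(\spt F,\,\Lambda^{c})}.
\end{align}
\end{lemma}

\begin{proof}
If $d>2$, connectedness is understood within the planes. The set $O$ of occupied sites is conserved, so $\rho_{\Lambda}$ is a mixture of states $\rho^{O}$ with definite $O$. The state $\rho^{O}$ is a product over the components of $O$ and the empty sites. The probability of $O$ is proportional to a product of weights, one for each component, which do not depend on $\Lambda$.

Restricting the trace to configurations that are empty on $Y$ shows that $Z_{\Lambda\setminus Y}\leq Z_{\Lambda}$. Lemma~\ref{trace} with $E=30|Y|$ then gives
\begin{equation}
\operatorname{Prob}(Y\subset O)\leq e^{-3\beta|Y|}\leq16^{-|Y|}.
\end{equation}
Let $O'$ be an independent copy of $O$. A given set $Y$ lies in $O\cup O'$ with probability at most $8^{-|Y|}$. Counting self-avoiding paths, the probability that $O\cup O'$ joins $\spt F$ to distance $r$ is at most $|\spt F|\,2^{-r}$.

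The covariance is the expectation of $\rho^{O}(FG)-\rho^{O'}(F)\rho^{O}(G)$. On the event that no component of $O\cup O'$ meets both supports, this equals $(\rho^{O}(F)-\rho^{O'}(F))\rho^{O}(G)$. Exchange $O$ and $O'$ on the components of $O\cup O'$ that meet $\spt F$. This involution preserves the event and the probabilities, and it reverses the sign of the last expression. Only the complementary event contributes, which proves the first bound.

For the second bound, draw $O'$ in $\Lambda'$ and consider $\rho^{O}(F)-\rho^{O'}(F)$. The same exchange is available unless one of the exchanged components leaves $\Lambda$.
\end{proof}

We next describe the trigger. It is a clock in the sense of Feynman and Kitaev \cite{KSV}, whose head shuttles between nested pairs of qubits as in Irani's construction \cite{Irani}.

Let $m\geq2$. Consider columns $1-m,\dots,m$ of one row, flanked by an amplifier symbol in column $-m$ and an empty site in column $m+1$. Let $c_{0}$ be the word with $\hr$ in column $0$ and $\fr$ elsewhere. Applying (M1)--(M4) from left to right as written, which we call \textit{forward}, produces words $c_{0},c_{1},\dots,c_{T}$. For $m=2$ they are
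\begin{gather*}
\fr\hr\fr\fr,\quad\fr\dn\hl\fr,\quad\fr\hl\dn\fr,\quad\hr\dn\dn\fr,\quad\dn\hr\dn\fr,\\
\dn\dn\hr\fr,\quad\dn\dn\dn\hl,\quad\dn\dn\hl\dn,\quad\dn\hl\dn\dn,\quad\hl\dn\dn\dn .
\end{gather*}

In general there are $m$ rounds. At the start of round $i$, the active sites fill columns $1-i,\dots,i-1$, with $\hr$ in column $1-i$. The head reaches column $i-1$ by $2i-2$ uses of (M1), enters column $i$ by (M2), and returns to column $1-i$ by $2i-1$ uses of (M3). If $i<m$, then (M4) starts the next round. Thus $T=2m^{2}+m-1$, and $c_{T}$ is the only one of these words with $\hl$ in column $1-m$.

The active sites of $c_{t}$ form one block with one head. The only moves involving this head lead to $c_{t+1}$ and $c_{t-1}$, as the following list shows.
\begin{itemize}
\item For $\hr$, the forward move is (M1) if its right neighbor is in the block, and (M2) if not. The backward move is (M1) if its left neighbor is in the block, and (M4) if not. There is no backward move from $c_{0}$.
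\item For $\hl$, the forward move is (M3) if its left neighbor is in the block, and (M4) if not. The backward move is (M3) if its right neighbor is in the block, and (M2) if not. There is no forward move from $c_{T}$.
\end{itemize}
The provisos in (M2) and (M4) exclude all other possibilities.

Let $P_{i}$ denote $P$ acting on the qubits in columns $1-i$ and $i$. These $m$ projections commute. Let $W_{t}$ be the ordered product of the swaps made in the first $t$ steps. The qubits in columns $1-i$ and $i$ are untouched before round $i$. That round carries the first of them to column $i-1$ and then applies $P$ to the two. Therefore
\begin{equation}\label{gauge}
V_{c_{t}\to c_{t+1}}=W_{t+1}Q_{t}W_{t}^{*},\qquad V_{c_{t+1}\to c_{t}}=W_{t}Q_{t}W_{t+1}^{*},
\end{equation}
where $Q_{t}=P_{i}$ at the (M2) step of round $i$, and $Q_{t}=1$ at all other steps.

The next lemma says that the trigger cannot be imitated. It assumes nothing about columns $2,\dots,m$, which will be traced out.

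\begin{lemma}\label{sound}
Let $s_{0}\to s_{1}\to\dots\to s_{k}$ be a sequence of moves, with data operators $V_{1},\dots,V_{k}$. Suppose that in $s_{0}$ some row has an amplifier symbol in column $-m$, agrees with $c_{0}$ in columns $1-m,\dots,1$, and is empty in column $m+1$. If column $1-m$ of this row carries $\hl$ in some $s_{j}$, then $V_{k}\cdots V_{1}(1-P_{i})=0$ for $1\leq i\leq m$.
\end{lemma}

\begin{proof}
We claim that for each $j$ there is a $t$ with the following property. In $s_{j}$, the row agrees with $c_{t}$ from column $1-m$ through the right end of the block of $c_{t}$, and the next site $y$ is inactive. This is true for $j=0$, and it is unaffected by (M5) and by moves in other rows.

Any remaining move changes a pair containing a head. Suppose first that this is the head of the block. The list above shows that $t$ changes by one. If the block grows to the right, the proviso in (M2) ensures that the new site $y$ is inactive. If it shrinks on the right, the new site $y$ carries $\fr$.

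Any other head lies left of column $-m$ or right of $y$. In the first case it cannot pass the amplifier symbol. In the second case it could change $y$ only by a forward move (M4), which is forbidden because the left neighbor of $y$ is active. This proves the claim.

If $\hl$ appears in column $1-m$, then $t=T$ at that moment, so the row reads $c_{T}$ in all $2m$ columns. The two flanking sites never take part in (M1)--(M4). Hence a row that reads one of $c_{0},\dots,c_{T}$ still does so after any move. Since moves are reversible, the row reads one of these words in every $s_{j}$, and in $s_{0}$ the word must be $c_{0}$.

The moves in these columns thus form a walk on $\{0,\dots,T\}$ that starts at $0$ and visits $T$. By \eqref{gauge}, the product of their data operators is $W_{t}P_{1}\cdots P_{m}$, where $t$ is the endpoint of the walk. All other moves act on other qubits, and the lemma follows.
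\end{proof}

\section{Quantum Spin Systems Which Remain Entangled at All Distances}

We now connect $h$ triggers to a tree of side $\ell$. Let $2\leq m\leq\ell$ and $1\leq h\leq\ell$, and assume that
\begin{equation}\label{budget}
J\log J\leq\ell^{2},\qquad\text{where } J=h(T+1)=h(2m^{2}+m).
\end{equation}
Let $\Gamma\subset\mathbb{Z}^{2}$ consist of three parts.
\begin{itemize}
\item The \textit{lines} are columns $1-m,\dots,m$ of rows $1,\dots,h$.
\item The \textit{gates} are the sites $(-m,y)$ with $1\leq y\leq h$. The lowest has type $\mathsf{g}_{0}$ and the others have type $\mathsf{g}_{1}$.
\item The \textit{square} is the image of the tree of Lemma~\ref{tree} under $x\mapsto(-m-1-x_{1},\,h-x_{2})$. A site has type $\mathsf{e}$ or $\mathsf{n}$ according as its parent lies east or north of it. The root has type $\mathsf{e}$, and we regard the top gate as its parent.
\end{itemize}
Let $\bar\Gamma$ be $\Gamma$ together with its nearest neighbors. Then $|\Gamma|\leq4\ell^{2}$ and $|\bar\Gamma|\leq20\ell^{2}$.

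Let $\Pi$ be the projection onto the control configurations in which
\begin{itemize}
\item the square and the gates have the stated types and are charged;
\item each line agrees with $c_{0}$ in columns $1-m,\dots,1$;
\item the sites $(m+1,y)$, $1\leq y\leq h$, are empty.
\end{itemize}
This is a product of one-site projections. Let $\Psi$ be the product of the $hm$ Bell projections $P_{i}$ belonging to the $h$ lines. It acts only on data qubits, so it commutes with $\Pi$.

\begin{lemma}\label{amplify}
There is a constant $C$, depending only on $U$ and $\varepsilon$, such that for all finite $\Lambda\subset\mathbb{Z}^{2}$ containing $\bar\Gamma$,
\begin{equation}
\rho_{\Lambda}(\Pi)\geq e^{-C\beta\ell^{2}},\qquad\rho_{\Lambda}\big(\Pi(1-\Psi)\big)\leq e^{-\ell^{2}}\rho_{\Lambda}(\Pi).
\end{equation}
\end{lemma}

\begin{proof}
We begin with an upper bound on the weight of $\Pi(1-\Psi)$. Let $\mathcal{K}$ be the span of all vectors
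\begin{equation}
|s_{k}\rangle\otimes V_{k}\cdots V_{1}(1-\Psi)\varphi ,
\end{equation}
where $s_{0}\to\dots\to s_{k}$ is a sequence of $k\geq0$ moves starting from a configuration allowed by $\Pi$. By \eqref{H}, this space is invariant under $H_{\Lambda}$. It contains the range of $\Pi(1-\Psi)$.

Suppose that a site of the square is discharged in $s_{k}$. Its parent must have been discharged at some earlier step. Following parents, the same is true of the top gate, and then of every gate below it. So each line has carried $\hl$ in column $1-m$. By Lemma~\ref{sound}, $V_{k}\cdots V_{1}$ annihilates the range of $1-P_{i}$ for every pair in every line. These ranges span the range of $1-\Psi$, so the vector is zero. Thus the whole square is charged on $\mathcal{K}$. Lemma~\ref{trace}, with $Y=\bar\Gamma$ and $E=U\ell^{2}$, and \eqref{27} give
\begin{equation}\label{fail}
\Tr\big(\Pi(1-\Psi)e^{-\beta H_{\Lambda}}\big)\leq e^{-\beta(U-540)\ell^{2}}Z_{\Lambda\setminus\bar\Gamma}.
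\end{equation}

Now we bound the weight of $\Pi$ from below. Let $a$ be the configuration on $\Gamma$ in which every line reads $c_{0}$ and the gates and the square are charged. Let $\psi$ be a unit data vector on $\Gamma$ with $\Psi\psi=\psi$. When $\bar\Gamma\setminus\Gamma$ is empty, $H_{\Lambda}$ acts as $H_{\Gamma}+H_{\Lambda\setminus\bar\Gamma}$. Keeping only part of the trace, we get
\begin{equation}\label{pass}
\Tr\big(\Pi e^{-\beta H_{\Lambda}}\big)\geq b\,Z_{\Lambda\setminus\bar\Gamma},\qquad b=\langle a\otimes\psi|\,e^{-\beta H_{\Gamma}}\,|a\otimes\psi\rangle .
\end{equation}

Consider the configurations $s$ on $\Gamma$ in which each line reads some $c_{t}$, the types are as stated, and the charges are arbitrary. Let $W(s)$ be the product over the lines of the corresponding operators $W_{t}$. By \eqref{gauge}, the orthonormal vectors $|s\rangle\otimes W(s)\psi$ span an invariant subspace, and in this basis
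\begin{equation}
-H_{\Gamma}=-30|\Gamma|-Un+UN_{-}+\varepsilon K .
\end{equation}
Here $n=\ell^{2}+h\leq2\ell^{2}$, the diagonal matrix $N_{-}$ counts discharged sites, and $K$ is the adjacency matrix of the moves. Both $N_{-}$ and $K$ have nonnegative entries. Dropping terms from their exponential series can therefore only decrease matrix elements, and entry by entry
\begin{equation}
e^{\beta(UN_{-}+\varepsilon K)}\geq e^{\varepsilon K/U}\,e^{(\beta-2/U)UN_{-}}\,e^{\varepsilon K/U}.
\end{equation}
Let $a''$ be the configuration in which every line reads $c_{T}$ and all $n$ amplifier sites are discharged. Keeping only this intermediate state, and putting $\gamma=\varepsilon/(2U)<1$, we find
\begin{equation}\label{b}
b\geq e^{-30\beta|\Gamma|-2n}\,\langle a''|e^{2\gamma K}|a\rangle^{2}.
\end{equation}

Let $a'$ agree with $a''$ except that the square is still charged. We can pass from $a$ to $a'$ in $J$ moves, by running each line to its end and then discharging the gates from the bottom up. We can pass from $a'$ to $a''$ in $\ell^{2}$ moves, by discharging the square in any growth order. By \eqref{hook}, Lemma~\ref{tree} and \eqref{budget}, which also implies $J\leq\ell^{2}$,
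\begin{equation}
\begin{split}
\langle a''|e^{2\gamma K}|a\rangle&\geq\langle a''|e^{\gamma K}|a'\rangle\,\langle a'|e^{\gamma K}|a\rangle\\
&\geq\frac{\gamma^{\ell^{2}}}{(\ell^{2})!}\cdot\frac{(\ell^{2})!}{\prod_{x}w(x)}\cdot\frac{\gamma^{J}}{J!}\;\geq\;\gamma^{2\ell^{2}}e^{-9\ell^{2}}.
\end{split}
\end{equation}
This is the step that requires two dimensions, since the growth orders must cancel the factorial $(\ell^{2})!$. Inserting it in \eqref{b} gives
\begin{equation}\label{bfinal}
b\geq\exp\Big(-\ell^{2}\big[120\beta+22+4\log(2U/\varepsilon)\big]\Big).
\end{equation}

Lemma~\ref{trace}, applied to the whole space with $E=0$, gives $Z_{\Lambda}\leq e^{540\beta\ell^{2}}Z_{\Lambda\setminus\bar\Gamma}$. With \eqref{pass} and \eqref{bfinal}, this proves the first inequality. Dividing \eqref{fail} by \eqref{pass}, we obtain
\begin{equation}
\frac{\rho_{\Lambda}(\Pi(1-\Psi))}{\rho_{\Lambda}(\Pi)}\leq\exp\Big(-\ell^{2}\big[\beta(U-660)-22-4\log(2U/\varepsilon)\big]\Big).
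\end{equation}
The bracket is at least $1$ by \eqref{U} and $\beta\geq1$.
\end{proof}

\begin{MT}
For the interaction \eqref{H} on $\mathbb{Z}^{d}$, $d\geq2$, and every $\beta\geq1$, statements (1), (2) and (3) of the Introduction hold.
\end{MT}

\begin{proof}
Statement (1) is Lemma~\ref{cluster}.

For (2) it suffices to work in one plane. Take $h=1$, $m=r+1$ and $\ell=\lceil3m\sqrt{\log m}\,\rceil$. Since $J\leq3m^{2}\leq m^{3}$, condition \eqref{budget} holds. Put
\begin{equation}
A=\Gamma\cap\{x_{1}\leq1\},\qquad B=\{(m,1),(m+1,1)\}.
\end{equation}
Then $|A|=O(r^{2}\log r)$, and $\Pi$ is the product of a projection on $A$ and a projection on $B$. The Bell projection $P_{m}$ acts on one qubit of $A$ and one of $B$, and $P_{m}\geq\Psi$. By Lemma~\ref{amplify},
\begin{equation}
\frac{\rho_{\Lambda}(\Pi P_{m})}{\rho_{\Lambda}(\Pi)}\geq1-e^{-\ell^{2}}\geq1-e^{-r^{2}}>\frac12 .
\end{equation}
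The denominator is bounded below uniformly in $\Lambda$, so the same inequality holds for $\omega$. If the state on $A\cup B$ were separable, (S1) would make the conditional state of the two qubits separable, and (S2) would bound the ratio by $\frac12$. So the state is entangled. Translating by $-e_{1}$ puts $A$ in $\{x_{1}\leq0\}$ and $B$ in $\{x_{1}\geq r\}$.

For (3), take $h=\ell=\lfloor L/2\rfloor$ and $m=\lfloor\frac13\sqrt{\ell/\log\ell}\,\rfloor$. Then $J\leq3\ell m^{2}\leq\ell^{2}/(3\log\ell)$, so \eqref{budget} holds. For large $L$ we have $m\geq2$, and $\bar\Gamma$ fits in each of the $(2L)^{d-2}$ planar sections of $\Lambda_{L}$. The Gibbs state is a product over these sections. Condition on $\Pi$ in all of them, and keep only the data qubits of the lines. By (S1), this does not increase the Schmidt number.

The qubits that remain form $N=\ell m(2L)^{d-2}$ pairs, each of which straddles the middle plane. By Lemma~\ref{amplify}, their state has fidelity at least $1-(2L)^{d-2}e^{-\ell^{2}}\geq\frac12$ with the product of $N$ Bell vectors. By (S2), $\SN_{L}\geq2^{N-1}$. Since $N$ is of order $L^{d-1/2}/\sqrt{\log L}$, the proof is complete.
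\end{proof}

A projected entangled pair state of bond dimension $\chi$ on $\Lambda_{L}$ has Schmidt rank at most $\chi^{(2L)^{d-1}}$ across the middle plane. By (3), any exact decomposition of our Gibbs state into such states needs $\log\chi\geq c'\sqrt{L/\log L}$ for some $c'>0$. The theorem of \cite{BCP} therefore has no analogue in higher dimensions, even with $\chi$ polynomial in $L$. A factor of $\log L$ remains between (3) and Theorem~\ref{upper}, and we do not know which is closer to the truth.

\section{Acknowledgements}

The key idea, that a lattice tree has enough growth orders to overcome the factorial in an imaginary-time expansion, is due to Bouch \cite{Bouch}, who credits J\'{o}zsef Beck with suggesting his trees and Elizabeth Kupin with the counting lemma. Move (M5) is a kinetic constraint of East-model type; the analogy between such models and operator growth is developed by Cao \cite{Cao2}. The clock, the shuttling head, the rank estimate and the exchange argument are adapted from \cite{KSV}, \cite{Irani}, \cite{AKLV} and \cite{vdB} respectively.

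\end{document}
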